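# A chromatic Milnor–Moore theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Heine identified the unit of the enveloping Hopf algebra adjunction with a completion map, and showed that it is an equivalence rationally. We prove that it is an equivalence in $K(n)$-local spectra, at every height and every odd prime. In particular, at odd primes all $v_1$-periodic loop spaces are $\Phi$-good. We prove the analogue for $E_2$-Hopf algebras in every $T(n)$-local category and at every prime, so all $v_n$-periodic double loop spaces are $\Phi$-good. We also show that invertibility of norm maps alone does not imply the Milnor–Moore theorem.

## 1. Introduction

Fix a prime $p$ and a height $n\ge1$. Let $\mathcal C$ be a stable presentably symmetric monoidal ∞-category. Write $\mathrm{Lie}(\mathcal C)$ for algebras over the shifted spectral Lie operad, denoted $\mathrm{Lie}(1)$ in [He].

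A *coalgebra* $C=\mathbb 1\oplus\bar C$ is a coaugmented $E_\infty$-coalgebra. An *$E_m$-Hopf algebra* is an $E_m$-group in coalgebras. We use the following background.

* There is an adjunction $\mathrm{CE}\dashv\mathrm{Prim}$ between Lie algebras and coalgebras. Here $\mathrm{CE}=\mathbb 1\oplus\mathrm{cot}$, and $\mathrm{cot}$ is left adjoint to the trivial Lie algebra functor. The functor $\mathrm{CE}$ preserves finite products. On underlying objects, $\mathrm{Prim}$ is right adjoint to the trivial coalgebra functor [He, §§3–4].
* Looping identifies $\mathrm{Lie}(\mathcal C)$ with its category of group objects. The inverse is the bar construction [He, §4].
* Placing $Y$ in filtration one gives $\mathrm{CE}(Y)$ a natural exhaustive coalgebra filtration with layers $\mathrm{Sym}^iY$. Its first reduced stage is the Hurewicz map $Y\to\mathrm{cot}\,Y$, and it splits for trivial $Y$ (see [GR], [Heu21]).

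Put $U_mX=\mathrm{CE}(\Omega^mX)$, an $E_m$-Hopf algebra. Up to the operadic shift, $U_1$ is Heine's enveloping Hopf algebra functor. The functor $U_m$ is fully faithful exactly when
$$\eta_Y\colon Y\to\mathrm{Prim}\,\mathrm{CE}(Y)$$
is an equivalence for all $m$-fold loop objects $Y$.

### Previous results

Rationally, $U_1$ is fully faithful, by Gaitsgory–Rozenblyum [GR]. Heine [He, Theorem 1.1] identifies its unit with nilpotent completion whenever all norm maps for symmetric groups are invertible. Heuts [Heu24, Theorem 2.1] identifies the unit of Koszul duality without that hypothesis, using divided power coalgebras. Neither identification says when the unit is invertible.

Let $\Phi$ be the Bousfield–Kuhn functor. A $v_n$-periodic homotopy type is *$\Phi$-good* if the Goodwillie tower of $\Phi$ converges on it. By [He, Theorem 1.3], the unit in $\mathrm{Sp}_{T(n)}$ is invertible at $X$ exactly when $\Omega X$ is $\Phi$-good. Citing [BM], Heine records the expectation that this always holds. I recall that Brantner, Hahn, Heuts and Yuan have announced work on this question, but I know of no written proof.

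The closest proved results I know are these.

* Shi [Sh] proves $T(n)$-local full faithfulness for the inverse limit, as $m\to\infty$, of higher enveloping algebra functors.
* Bousfield and Barkan–Heuts–Shi [BHS] show that $T(n)$-homology detects $v_n$-periodic equivalences of torsion H-spaces.
* Convergence is known for spheres [AM], $K(n)$-locally for special unitary and symplectic groups [BR], and for certain H-spaces at height one [Kj], [vN]. It fails for wedges of spheres [BH].

### New results

**Theorem A.** *Let $p$ be odd.*

1. *For every $n\ge 1$, the functor $U_1\colon\mathrm{Lie}(\mathrm{Sp}_{K(n)})\to\mathrm{Hopf}(\mathrm{Sp}_{K(n)})$ is fully faithful.*
2. *The loop space of every $v_1$-periodic homotopy type is $\Phi$-good.*
3. *For every simply connected H-space $Y$, there is a natural equivalence $L_{K(n)}\Phi Y\simeq\mathrm{Prim}(L_{K(n)}\Sigma^\infty_+Y)$.*

Call $\mathcal C$ *$T(n)$-local* if $T(n)$-acyclic spectra act on it by zero, and similarly for $K(n)$. Such categories have invertible norm maps (Kuhn; see [CSY]), so they satisfy Heine's hypothesis.

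**Theorem B.** *Let $p$ be any prime.*

1. *For every $T(n)$-local $\mathcal C$ and every $m\ge2$, the functor $U_m$ is fully faithful.*
2. *The double loop space of every $v_n$-periodic homotopy type is $\Phi$-good.*
3. *For every pointed space $X$, there is a natural equivalence $\Phi\Omega^2X\simeq\mathrm{Prim}(L_{T(n)}\Sigma^\infty_+\Omega^2X)$.*

**Theorem C.** *For every $p$ and $n\geq1$ there is a $K(n)$-local $\mathcal C$ for which $U_1$ is not fully faithful.*

Thus the bound $m\ge2$ in Theorem B(1) is sharp. I do not settle the single-loop question in $\mathrm{Sp}_{T(n)}$ itself for $n\ge2$, or at $p=2$.

## 2. Primitives as a weighted limit

We enlarge the universe when forming Ind- and Pro-categories. Unless stated otherwise, functors on pointed categories are reduced.

Given $\omega\colon\mathcal A^{op}\to\mathrm{Sp}$ and $G\colon\mathcal A^{op}\to\mathcal C$, define $\{\omega,G\}\in\mathcal C$ by
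$$\mathrm{Map}(V,\{\omega,G\})=\mathrm{Nat}(\omega\otimes V,G).$$
For $h_W=\Sigma^\infty\mathrm{Map}_*(-,W)$ we have $\{h_W,G\}=G(W)$. Exponents denote pointed cotensors.

For a functor $M$ from finite pointed sets to a cocomplete stable category, put
$$\partial M=\operatorname{colim}_i\Sigma^{-i}|M(S^i_\bullet)|.$$
For space-valued $M$, first apply $\Sigma^\infty$. This gives the spectrum of the Γ-space $M$.

Let $\delta(S)=\mathbb S^S$ for $S\in\mathrm{Fin}_*$. Then $\delta=\operatorname{colim}_i\Sigma^{-i}|h_{S^i_\bullet}|$. Taking skeleta, write $\delta$ as a sequential colimit of finite complexes of representables $\delta_r$. Note that $\{\delta,V^{(-)}\}=V$.

**Lemma 2.1** (Pirashvili's vanishing lemma). $\{\delta,G\otimes G'\}=0$.

*Proof.* The left Kan extension of $\delta$ along the diagonal of $\mathrm{Fin}_*$ is
$$(S,S')\mapsto\delta(S\vee S')=\delta(S)\oplus\delta(S').$$
The two summands are left Kan extended from $\mathrm{Fin}_*\times\{*\}$ and $\{*\}\times\mathrm{Fin}_*$. The functor $G(S)\otimes G'(S')$ vanishes on both. ∎

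For a coalgebra $C$, put
$$G_C(S)=\overline{C^S},\qquad \mathrm{Prim}_rC=\{\delta_r,G_C\}.$$
Each $\mathrm{Prim}_rC$ is finitely built from the objects $\overline{C^{\otimes s}}$. Its formation commutes with exact symmetric monoidal functors.

The maps $(\mathrm{Prim}\,C)^S=\mathrm{Prim}(C^S)\to G_C(S)$ give a map
$$\mathrm{Prim}\,C\to\{\delta,G_C\}=\lim_r\mathrm{Prim}_rC.$$

**Lemma 2.2.** *This map is an equivalence, both in $\mathcal C$ and in $\mathrm{Pro}(\mathcal C)$.*

*Proof.* In $\mathrm{Pro}(\mathcal C)^{op}=\mathrm{Ind}(\mathcal C^{op})$, this is the usual formula $\partial(S\mapsto\overline{R^{\otimes S}})$ for the indecomposables of an augmented commutative algebra $R$. Both sides preserve sifted colimits. They agree on free algebras, because $\partial(S\mapsto S^{\wedge i})=0$ for $i\ge2$.

The statement in $\mathcal C$ follows by mapping in trivial coalgebras, since $\mathcal C\to\mathrm{Pro}(\mathcal C)$ is fully faithful, exact and symmetric monoidal. ∎

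Under this equivalence, $\eta_Y$ is adjoint to the Hurewicz maps $Y^S\to\mathrm{cot}(Y^S)$.

## 3. Double loops

We use three properties of $\Phi\colon\mathcal S_*\to\mathrm{Sp}_{T(n)}$: it preserves finite limits, it preserves filtered colimits, and $\Phi\Omega^\infty\simeq L_{T(n)}$ [Ku].

Let $F$ be any finite spectrum of type $n$. Its localization is compact in $\mathrm{Sp}_{T(n)}$, and $F\otimes-$ is conservative on every $T(n)$-local category.

Let $\mathcal W\subset\mathcal S_*$ be the full subcategory of finite wedges of spheres of dimension at least two. Let $j=\Sigma^2\colon\mathrm{Fin}_*\to\mathcal W$. In this section we localize all weights at $T(n)$, which does not change weighted limits in a $T(n)$-local category. Put $D(W)=(\mathbb S^2)^W$, so that $j^*D=\delta$.

**Proposition 3.1.** *The map $j_!\delta\to D$ is an equivalence, and $F\otimes D$ is a retract of a shift of $F\otimes h_{S^N}$ for some $N$.*

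*Proof.* We have $j_!\delta(W)=\partial\,\mathrm{Map}_*(W,\Sigma^2-)$. Since $\partial$ preserves finite products of Γ-spaces, it suffices to treat spheres $W$.

Let $M_i=\Omega^i\Sigma^2(-)$, and let $M_i^\circ$ be its base component. Realization commutes with looping of connected spaces, so $\partial M_{i+1}=\Omega\,\partial M_i^\circ$. For $i\le1$ we have $M_i^\circ=M_i$. For $i\ge2$, realizing a fibre sequence of groups gives a fibre sequence
$$\partial M_i^\circ\to\partial M_i\to\partial\pi_0M_i .$$
The functor $\pi_0M_i$ takes values in abelian groups. Hence the last term is an $H\mathbb Z$-module, and so is $T(n)$-acyclic. By induction, $\partial M_i\to\Omega^i\mathbb S^2$ is a $T(n)$-equivalence. This proves the first claim.

For the second, apply $\Phi$ to
$$\mathrm{Map}_*(W,S^N)\to\Omega^\infty\Sigma^\infty\mathrm{Map}_*(W,S^N)\to\mathrm{Map}_*(W,\Omega^\infty\mathbb S^N).$$
This factors $(\Phi S^N)^W\to(L_{T(n)}\mathbb S^N)^W$ through $h_{S^N}(W)$, naturally in $W$. Now $\operatorname{colim}_N\Omega^N\Phi S^N=L_{T(n)}\mathbb S$. By compactness, $F\otimes\Phi S^N\to F\otimes L_{T(n)}\mathbb S^N$ has a section for large $N$. This gives the retraction. ∎

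**Corollary 3.2.** *Let $\mathcal C$ be $T(n)$-local and let $G\colon\mathcal W^{op}\to\mathcal C$.*

1. *The functor $G\mapsto\{\delta,j^*G\}$ preserves all colimits.*
2. *The tower $F\otimes\{\delta_r,j^*G\}$ is pro-constant, with value $F\otimes\{\delta,j^*G\}$.*

*Proof.* Apply Proposition 3.1 to the dual $F^\vee$. Then $F\otimes\{\delta,j^*G\}=\{F^\vee\otimes D,G\}$ is naturally a retract of a shift of $F\otimes G(S^N)$. This gives (1).

The weights $F^\vee\otimes j_!(\delta/\delta_r)$ are compact and have colimit zero. So each maps by zero to a later one, which gives (2). ∎

**Proof of Theorem B.** (1) Let $Y=\Omega^2X$ and $G(W)=\mathrm{cot}(X^W)$. Then $j^*G=G_{\mathrm{CE}(Y)}$. The functor $G$ has an exhaustive filtration with layers $((X^W)^{\otimes i})_{h\Sigma_i}$. By Corollary 3.2(1) and Lemma 2.1, $\{\delta,j^*-\}$ kills the quotient of $G$ by its first stage. On the inclusion of the first stage it gives $\eta_Y$. Hence $\eta_Y$ is an equivalence.

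(2) Combine (1) with [He, Theorem 1.3].

(3) For a pointed space $Z$, the maps
$$(\Phi Z)^S=\Phi(Z^S)\to\Phi\Omega^\infty\Sigma^\infty (Z^S)$$
define a natural map $c_Z\colon\Phi Z\to\mathrm{Prim}(L_{T(n)}\Sigma^\infty_+Z)$. Put $G_X(W)=L_{T(n)}\Sigma^\infty X^W$ and $\Psi X=\{\delta,j^*G_X\}$. We show that $c\colon\Phi\Omega^2\to\Psi$ is an equivalence.

First take $X=\Omega^\infty E$. Let $M$ be a functor from $\mathcal W^{op}$ to connective spectra. The bar construction filters the cofibre of
$$\Sigma\Sigma^\infty\Omega^\infty M\to\Sigma^\infty\Omega^\infty\Sigma M$$
by smash powers of exponent at least two. So $\{\delta,j^*L_{T(n)}-\}$ inverts this map. Iterating and passing to the colimit, it inverts $\Sigma^\infty\Omega^\infty M\to M$. Taking $M(W)=\tau_{\ge0}E^W$ gives $\Psi X\simeq\Omega^2L_{T(n)}E$. By the triangle identity, this is inverse to $c$.

Next, $\Psi$ preserves filtered colimits by Corollary 3.2. It also preserves cotensors by a finite complex $V$. Indeed, Freudenthal's theorem gives $D=\operatorname{colim}_i\Sigma^{2-i}h_{S^i}$, so $\Psi X=\lim_i\Sigma^{i-2}G_X(S^i)$. It also shows that
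$$\operatorname{colim}_i\Sigma^{-i}V\otimes h_{S^i}\to\operatorname{colim}_i\Sigma^{-i}h_{S^i\wedge V}$$
is an equivalence of weights on all finite complexes.

Now let $V$ have type $n$ and a $v_n$ self-map $v$. For any $X$, the telescope $v^{-1}X^V$ is an infinite loop space. Since $v$ is a $T(n)$-equivalence, the value of $c$ on this telescope is the $V$-cotensor of its value on $X$. Hence $c$ is an equivalence on $X$. ∎

## 4. A rigidity statement

In §§4–6, $p$ is odd and $k=\mathbb F_p$. Put $K_*Z=K(n)_*Z/(v_n-1)$, regarded as a $\mathbb Z/2$-graded vector space. This extends to a symmetric monoidal homological functor
$$K_*\colon\mathcal P=\mathrm{Pro}(\mathrm{Sp}_{K(n)})\to\mathcal V=\mathrm{Pro}(\mathbb Z/2\text{-graded }k\text{-vector spaces})$$
that preserves cofiltered limits.

In $\mathcal V$, tensor products and cofiltered limits are exact and commute with each other. So the spectral sequences of towers and of complete decreasing filtrations converge, with $E_\infty=\lim_rE_r$ formed in $\mathcal V$. We define Tor and Cotor by bar and cobar complexes.

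The next result is in the spirit of Bousfield's "key lemma" on unstable localizations.

**Proposition 4.1.** *Let $B$ be an $E_2$-Hopf algebra in $\mathcal P$ with $\mathrm{Tor}^{K_*B}_s(k,k)=0$ for $s>0$. Then $K_*\mathrm{Prim}\,B=0$.*

*Proof.* Let $\mathcal D$ be the quotient of $\mathrm{Ind}(\mathcal P)$ by the kernel of $K_*\colon\mathrm{Ind}(\mathcal P)\to\mathrm{Ind}(\mathcal V)$. This kernel is an accessible localizing ideal. So $\mathcal D$ is presentably symmetric monoidal and $K(n)$-local, and $K_*$ is conservative on it. We work in $\mathcal D$, and regard $B$ as an algebra using its first multiplication.

Let $P=B^{\otimes s}$ and $P'=B^{\otimes t}$. Their homology algebras are commutative. Suppose $K_*P$ acts trivially on the homology of a $P$-module $M$. Then the bar spectral sequence shows that $M\to\mathbb 1\otimes_PM$ is an equivalence. Consequently, restriction along $P\to\mathbb 1$ is fully faithful, and its image contains every such $M$. The same holds for $P$-modules in right $P'$-modules.

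*The space $\mathrm{Map}_{\mathrm{Alg}}(P,P')$ is discrete.* It is the space of left $P$-actions on the right $P'$-module $P'$ [HA, §4.7.1]. Its loop space at a point is therefore a fibre of
$$\mathrm{Map}_{P\otimes P^{op}}(P,P')\to\mathrm{Map}(\mathbb 1,P').$$
Since $P$ is a Hopf algebra, the bimodule $P$ is induced from $\mathbb 1$ along the antidiagonal. So the source is $\mathrm{Map}_P(\mathbb 1,P')$ for the adjoint action. That action is trivial on homology, so the displayed map is an equivalence.

The second multiplication thus makes $B$ a cocommutative Hopf algebra in an ordinary category, namely the full subcategory of $\mathrm{Alg}(\mathcal D)$ on the $B^{\otimes s}$. Its commutator $B\otimes B\to B$ is trivial on homology. By the second paragraph, the corresponding action of $B\otimes B$ on the right $B$-module $B$ is trivial. So the commutator is trivial as an algebra map, and this Hopf algebra is commutative.

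It follows that $G_B$ extends along $\iota\colon S\mapsto\tilde{\mathbb Z}[S]$ to a functor $G'$ on finitely generated free abelian groups. The weight
$$\iota_!\delta(\mathbb Z^s)=\partial\,\mathrm{Hom}(\mathbb Z^s,\tilde{\mathbb Z}[-])$$
takes values in $H\mathbb Z$-modules. Hence $\{\delta,G_B\}=\{\iota_!\delta,G'\}=0$ in $\mathcal D$.

Finally, an $E_2$-group is a product-preserving presheaf on finite wedges of 2-spheres. So, after Kan extension, $G_B$ has the form $j^*G$. By Corollary 3.2(2), the tower $F\otimes\mathrm{Prim}_rB$ is pro-zero in $\mathcal D$. Therefore $\lim_rK_*\mathrm{Prim}_rB=0$ in $\mathcal V$. Now apply Lemma 2.2. ∎

## 5. The failure of Eilenberg–Moore convergence

Let $A$ be an $E_2$-Hopf algebra in $\mathrm{Sp}_{K(n)}$ such that the coalgebra $R=K_*A$ is conilpotent. Let $H=\mathbb 1\otimes_A\mathbb 1$. In coalgebras in $\mathcal P$, form the $E_2$-Hopf algebras
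$$\hat A=\Omega H=\mathrm{Tot}\,H^{\otimes\bullet},\qquad B=\mathrm{fib}(A\to\hat A)=\mathrm{Tot}(A\otimes\hat A^{\otimes\bullet}).$$

**Proposition 5.1.** $\mathrm{Tor}_s^{K_*B}(k,k)=0$ *for $s>0$.*

The proof occupies this section. Parity always means total parity. We twice use the following standard observation.

**(∗)** Let $d$ be both a derivation and a coderivation of a bicommutative Hopf algebra with antipode $\chi$. Then $\theta(x)=\sum d(x')\chi(x'')$ kills decomposables and has primitive values, and $d(x)=\sum\theta(x')x''$.

### Step 0. Hopf algebras

Let $\mathfrak m$ be the augmentation ideal of $R$, and put $Q=\mathfrak m/\mathfrak m^2$. Since $p$ is odd, $R=R_0\otimes\Lambda(Q_{odd})$ with $R_0$ even. Write $\varphi$ for the Frobenius of $R_0$. Write $R[\varphi^a]$ and $\varphi^aR$ for the Hopf kernel and image of its iterates.

We use these facts about commutative unipotent group schemes [DG, III.3 and V.1].

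* The Dieudonné module functor $M$ is an exact equivalence, and $Q_{ev}=M/\varphi M$. In particular, indecomposables are exact on even Hopf algebras with trivial Frobenius.
* Such a Hopf algebra is flat over each Hopf subalgebra, and is a cofree comodule over each quotient.
* It is a filtered union of finitely generated Hopf subalgebras. Their completions have the form $k[[x_1,\dots,x_s]]/(x_1^{q_1},\dots,x_t^{q_t})$, with each $q_i$ a power of $p$.

By the last fact, $\mathrm{Tor}^R(k,k)$ is naturally the free divided power Hopf algebra on $\sigma Q$ in degree one and an even space $L$ in degree two. Here $L$ is the first André–Quillen homology of $R_0$ with coefficients in $k$.

Higher André–Quillen homology vanishes, so $L$ is a left exact functor of $R_0$. Frobenius acts on it by zero. Hence
$$L=L(R[\varphi])=Q(R[\varphi])=\ker(\varphi\colon M\to M).$$
An element $x$ of the augmentation ideal of $R[\varphi]$ corresponds to the transpotence $[x|x^{p-1}]$. Put
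$$L^a=L(\varphi^aR)=\ker\varphi\cap\varphi^aM.$$
In $\mathcal V$, put $L^\infty=\lim_aL^a$ and $R^\infty=\lim_a\varphi^aR$.

### Step 1. The bar spectral sequence

The skeletal filtration of $H$ gives a spectral sequence of Hopf algebras, as in [RW]:
$$E^2=\Lambda(\sigma Q_{ev})\otimes C\ \Rightarrow\ K_*H,\qquad C=\Gamma(\sigma Q_{odd}\oplus L).$$
Here $\Gamma$ denotes divided powers. We grade by filtration.

We show inductively that $E^r=\Lambda(O^r)\otimes C^r$, where:

* $O^r$ is a quotient of $\sigma Q_{ev}$;
* $C^r$ is a Hopf subalgebra of $C$;
* the Verschiebung $Q_{ps}C^r\to Q_sC^r$ is onto for $s\ge r$.

This holds for $r=2$. By (∗), degree and parity, $d^r$ is determined by a map $\theta\colon Q_{r+1}C^r\to O^r$. Let $J^r$ be its image, regarded as an even space in degree $r+1$.

The map $\theta$ lifts to a Hopf map $C^r\to\Gamma(J^r)$. The indecomposables of the target are copies of $J^r$ in the degrees $p^i(r+1)$, identified with each other by Verschiebung. So the inductive hypothesis makes this map surjective. Its Hopf kernel $C^{r+1}$ satisfies the Verschiebung condition for $s\ge r+1$.

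As a comodule, $C^r\cong\Gamma(J^r)\otimes C^{r+1}$. Thus $d^r$ is a Koszul differential, with homology $\Lambda(O^r/\mathrm{im}\,\theta)\otimes C^{r+1}$. This completes the induction.

So $E^\infty=\Lambda(O^\infty)\otimes C^\infty$. The quotient $C/\!/C^\infty$ has trivial Frobenius and surjective Verschiebung, and is therefore $\Gamma(\bigoplus_rJ^r)$. Hence $C^\infty$ is dual to a complete intersection with relations dual to the $J^r$.

Apply Tate's calculation for complete intersections [Ta], extended by filtered colimits. It shows that $\mathrm{Cotor}^{E^\infty}(k,k)$ is free graded commutative on:

* $E^\infty_1\oplus L$, in cobar degree one;
* the classes $[\bar\Delta t]$, in cobar degree two, where $t\in C^r_{r+1}$ runs through lifts of a basis of $J^r$, for each $r$.

Here $\bar\Delta t\in C^\infty\otimes C^\infty$, because $C^r=C^\infty$ in degrees at most $r$.

### Step 2. The cobar cohomology of $K_*H$

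Let $I=\mathrm{fib}(A\to\mathbb 1)$ and $I^c=I^{\otimes_Ac}$. The cosimplicial object $H^{\otimes\bullet}$ is the resolution of $A$ by the monad $\mathbb 1\otimes_A-$. Hence, as left $A$-modules,
$$\hat A=\lim_cA/I^c,\qquad I^c/I^{c+1}=(\Sigma^{-1}\bar H)^{\otimes c}.\tag{1}$$
This tower gives a multiplicative spectral sequence with $E_2=\mathrm{Cotor}^{K_*H}(k,k)$.

Let $\mathfrak m_2$ be the image of $K_*I^2\to\mathfrak m$. Put $Q'=\mathfrak m/\mathfrak m_2$ and $Q''=\mathfrak m_2/\mathfrak m^2$. Then $\sigma Q'=E^\infty_1$, and $Q''$ is filtered by the $J^r$. There are well-defined maps $Q'\to E_2^1$ and $\mathfrak m_2\to E_2^2$, whose values are permanent cycles.

We lift the generators found in Step 1 to $E_2$. Those in $E_1^\infty$ lift to $Q'$.

For $L$, use that $\Sigma^{-1}\mathrm{sk}_2\bar H$ is the cofibre of $I\otimes I\to I$, which maps to the cofibre of $I^2\to I$. Let $\beta\colon K_*(I/I^2)\to K_{*-1}I^2$ be the boundary map; its kernel is $Q'$. A bar cycle $z\in\mathfrak m\otimes\mathfrak m$ then determines a class $e(z)\in K_*(I/I^2)/Q'$ with leading term $z$, and
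$$\beta e(z)=\pm(\text{image of }z\text{ in }K_*I^2).\tag{2}$$
For $z=x\otimes x^{p-1}$, the right side lifts to $K_*I^p$. Since $p\ge3$, the class $e(z)$ is a cobar cocycle.

For $t\in C^r_{r+1}$, choose a representative in $K_*(\mathrm{sk}_{r+1}H/\mathrm{sk}_1H)$. Since $H/\mathrm{sk}_1H=\Sigma^2I^2$, it gives a class in $K_*I^2$ whose image in $\mathfrak m$ represents $\theta(t)$. The map
$$\Sigma^2I^2\to\Sigma^2I^2/I^3=\bar H^{\otimes2}$$
extends the reduced diagonal. It respects skeletal filtrations, as one sees by forming (1) in filtered objects with $I$ in filtration one. So the resulting cocycle has leading term $\bar\Delta t$.

All generators lift, so the algebraic spectral sequence $\mathrm{Cotor}^{E^\infty}\Rightarrow\mathrm{Cotor}^{K_*H}$ collapses. The target is graded commutative, since $K_*H$ is a Hopf algebra. We conclude:

*$E_2$ is free graded commutative on $Q'$ and an odd copy of $L$ in degree one, and on lifts of $Q''$ in degree two.*

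By construction, $\beta$ is injective on this copy of $L$.

### Step 3. The homology of $\hat A$

Let $Q^{[a]}\subset Q$ be the image of $Q(R[\varphi^a])$. The Dieudonné description shows that $\varphi^a$ induces
$$Q^{[a+1]}/Q^{[a]}\cong L^a/L^{a+1}.$$

Choose a basis of $\bigcup_aQ^{[a]}$ adapted to this flag and to $Q''$. Represent it by elements $y_i\in\mathfrak m\cap R[\varphi^{a_i+1}]$, with $a_i$ minimal. Extend it by elements $z_l$ to a homogeneous basis of $Q$ adapted to $Q''$. Give a basis element weight two if it lies in $Q''$, and weight one otherwise.

Write $w_i$ for the weight of $y_i$. Put $q_i=p^{a_i+1}$ and $\ell_i=[y_i^{q_i/p}]\in L$. For every $a$,
$$L=\langle\ell_i:a_i<a\rangle\oplus L^a.$$

By (2), $\beta\ell_i$ lifts, up to sign, to the $q_i$-th power of $y_i$ in $K_*I^{w_iq_i}$. Thus
$$d_{w_iq_i-1}\ell_i=\pm y_i^{q_i}.$$
For the same reason, $L^a$ survives to page $p^{a+1}-1$. Since $2p^a<p^{a+1}$, multiplicativity gives
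$$E_{p^{a+1}-1}=\Lambda(L^a)\otimes\mathrm{Sym}(y_i,z_l)/(y_i^{q_i}:a_i<a).$$
Hence $N=K_*\hat A$ is a complete filtered Hopf algebra in $\mathcal V$ with
$$\mathrm{gr}\,N=\Lambda(L^\infty)\otimes R',\qquad R'=\mathrm{Sym}(y_i,z_l)/(y_i^{q_i}).\tag{3}$$

Filter $R$ multiplicatively, with $\mathfrak m$ in weight one and $\mathfrak m_2$ in weight two. Since $y_i^{q_i}=0$ in $R$, we have maps
$$R'\twoheadrightarrow\mathrm{gr}\,R\to\mathrm{gr}\,N.$$
The composite is injective, so $\mathrm{gr}\,R=R'$. This filtration is cofinal with the $\mathfrak m$-adic one. Therefore $\hat R=\lim_cR/\mathfrak m^c$ is a Hopf subalgebra of $N$, with associated graded $R'$.

The space $L^\infty$ has weight one, so it is primitive in $\mathrm{gr}\,N$. Thus (3) is an isomorphism of Hopf algebras.

### Step 4. A cobar calculation

We claim that
$$\mathrm{Cotor}^{\hat R}(R,k)=R^\infty,\quad\text{concentrated in degree zero}.\tag{4}$$
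This is a form of Ogus's calculation of infinitesimal cohomology in characteristic $p$. We prove it directly, since $R$ need not have finite type.

Put $R_a=R/\!/\varphi^aR$. Then $\hat R=\lim_a\hat R_a$, and $R\cong\varphi^aR\otimes R_a$ as an $R_a$-comodule. So it suffices to prove $\mathrm{Cotor}^{\hat R_a}(R_a,k)=k$.

Shearing identifies this cobar complex with $\lim_cR_a^{\otimes\bullet+1}/\mathfrak d^c$. Here $R_a^{\otimes\bullet+1}$ is the Amitsur complex, which has cohomology $k$, and $\mathfrak d$ is the kernel of multiplication to $R_a$. It therefore suffices to find $b=b(a,t)$ such that
$$H^t(\mathfrak d^{c+b})\to H^t(\mathfrak d^c)$$
is zero for all $c\ge1$.

Such a uniform statement passes to filtered unions. So we may assume that $R_a$ is a finite tensor product of algebras $\Lambda[x]$ and $k[x]/x^{p^e}$ with $e\le a$.

There are finitely many possible factors, and each has a degreewise finite $\mathfrak d$-adic filtration. Hence their Amitsur complexes have contractions $h$ onto $k$ that lower filtration by at most a common $b$ in degrees $\le t$. The projections $\pi$ onto $k$ preserve filtration. On a tensor product, the contraction
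$$\sum\pi\otimes\dots\otimes\pi\otimes h\otimes1\otimes\dots\otimes1$$
has the same bound. The Eilenberg–Zilber maps and homotopies preserve filtration. This proves (4).

### Step 5. The homology of $B$

Filter the cobar complex and use (3). This gives
$$\mathrm{Cotor}^{N,t}(\hat R,k)=\mathrm{Sym}^tL^\infty,$$
since the spectral sequence is even and therefore collapses. The $\hat R$-coaction on this is trivial. Indeed, in $\mathcal V^{op}$ the algebra $\hat R$ is a quotient of $N$, and $N$ acts on $\mathrm{Tor}^N(\hat R,k)$ through $k$.

The change-of-coalgebras spectral sequence and (4) now give
$$\mathrm{Cotor}^{N,t}(R,k)\cong R^\infty\otimes\mathrm{Sym}^tL^\infty .$$
This isomorphism is multiplicative, since it is induced by the coaction $R\to R\otimes\hat R$.

The left side is the $E_2$-page for $B=\mathrm{Tot}(A\otimes\hat A^{\otimes\bullet})$, and it is even. So $K_*B$ is a complete filtered algebra with
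$$\mathrm{gr}\,K_*B=R^\infty\otimes\mathrm{Sym}\,L^\infty.\tag{5}$$

### Step 6. Vanishing of Tor

Let $\mathfrak b$ be the augmentation ideal of $K_*B$, and let $\mathfrak n=\ker(K_*B\to R^\infty)$. Filtering the bar complex by (5) gives
$$\mathrm{Tor}^{K_*B}(R^\infty,k)=\Lambda(L^\infty),\qquad\mathrm{Tor}_1=\mathfrak n/\mathfrak b\mathfrak n=L^\infty .$$
There are no differentials, because weight equals homological degree.

The maps $Q(\varphi^{a+1}R)\to Q(\varphi^aR)$ are zero. So Step 0 gives $\mathrm{Tor}^{R^\infty}(k,k)=\Gamma(L^\infty)$. We obtain a change-of-rings spectral sequence of Hopf algebras
$$E^2=\Gamma(L^\infty)\otimes\Lambda(L^\infty)\ \Rightarrow\ \mathrm{Tor}^{K_*B}(k,k).$$
By (∗), $d^2$ is the Koszul differential of the transgression $\tau\colon L^\infty\to L^\infty$. It suffices to show that $\tau=\pm\mathrm{id}$.

We use element notation for diagram chases in $\mathcal V$. To compute $\tau\ell$, lift a bar cycle for $\ell$ to $z\in\mathfrak b\otimes\mathfrak b$. Then $\tau\ell$ is the class of its product $\mu z\in\mathfrak n$.

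The square defining $B$ gives a $B$-linear map
$$\rho\colon\bar B\to\mathrm{fib}(A\to\hat A)\to I^2$$
lifting $\bar B\to I$. We compute $\rho(\mu z)$ in two ways.

First, an element of $\mathfrak n$ has a leading cocycle in $R\otimes\bar N$. To find its image under $\rho$, apply $\varepsilon\otimes1$, project to $\mathrm{gr}^1N/Q'=L^\infty$, and apply $\pm\beta$. The steps before $\beta$ give exactly the projection $\mathfrak n\to\mathfrak n/\mathfrak b\mathfrak n$. Hence $\rho(\mu z)=\pm\beta(\tau\ell)$.

Second, the action $I\otimes I^2\to I^2$ factors as $I\otimes I^2\to I\otimes I\to I^2$. By linearity, $\rho(\mu z)$ is therefore the image of $z$ under
$$\mathfrak b\otimes\mathfrak b\to\mathfrak m\otimes\mathfrak m\to K_*I^2.$$
By (2), this is $\pm\beta\ell$.

Since $\beta$ is a monomorphism on $L^\infty\subset L$, we get $\tau=\pm\mathrm{id}$. This proves Proposition 5.1. ∎

## 6. Proof of Theorem A

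**Theorem 6.1.** *Let $p$ be odd, and let $A$ be an $E_2$-Hopf algebra in $\mathrm{Sp}_{K(n)}$ with $K_*A$ conilpotent. Then $\mathrm{Prim}\,A\to\Omega\,\mathrm{Prim}(\mathbb 1\otimes_A\mathbb 1)$ is an equivalence.*

*Proof.* Keep the notation of §5, and let $Z_r=\mathrm{fib}(\mathrm{Prim}_rA\to\Omega\,\mathrm{Prim}_rH)$. Primitives in $\mathcal P$ preserve limits, so the pro-object $(Z_r)$ is $\mathrm{Prim}\,B$. By Propositions 4.1 and 5.1, the tower $K_*Z_r$ is pro-zero.

The spectra $E$ for which $\pi_*(E\otimes Z_r)$ is pro-zero form a thick subcategory containing all $K(n)$-modules. By the Hopkins–Ravenel theorem, any such subcategory contains $L_nF$ (see [HS, §8]). Hence $F\otimes\lim_rZ_r=0$ in spectra. The limit is $K(n)$-local, so it vanishes. ∎

For Theorem A(1), let $Y=\Omega X$ and $A=\mathrm{CE}(\Omega Y)$. The coalgebra filtration from §1 shows that $K_*A$ is conilpotent. Also $\mathbb 1\otimes_A\mathbb 1=\mathrm{CE}(Y)$. The map $\Omega\eta_Y$ is the composite
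$$\Omega Y\to\mathrm{Prim}\,A\to\Omega\,\mathrm{Prim}\,\mathrm{CE}(Y).$$
Both maps are equivalences, by Theorem B(1) and Theorem 6.1.

Part (2) follows from (1), the equality $\mathrm{Sp}_{T(1)}=\mathrm{Sp}_{K(1)}$, and [He, Theorem 1.3].

For (3), consider the natural map $L_{K(n)}\Phi Y\to\mathrm{Prim}(L_{K(n)}\Sigma^\infty_+Y)$ induced by $c_Y$. By James's theorem, $Y$ is a retract of $\Omega\Sigma Y$. So we may assume that $Y$ is a simply connected loop space.

Take $A=L_{K(n)}\Sigma^\infty_+\Omega Y$. Its homology is conilpotent because $\Omega Y$ is connected. Pro-constancy in Corollary 3.2(2) is preserved by $L_{K(n)}$, so Theorem B(3) gives $\mathrm{Prim}\,A\simeq L_{K(n)}\Phi\Omega Y$. Now apply Theorem 6.1. ∎

## 7. Proof of Theorem C

Let $p$ be any prime, $K=K(n)$ and $\mathcal K=\mathrm{Sp}_{K(n)}$. Let $\mathcal L$ be the category of compact objects of $\mathrm{Lie}(\mathcal K)$.

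Let $\mathcal R=\mathrm{Fun}(\mathcal L,\mathcal K)$, consisting of all functors, with the pointwise tensor product. We identify it with the functors on $\mathrm{Lie}(\mathcal K)$ that preserve filtered colimits. Let $\mathbf X\in\mathrm{Lie}(\mathcal R)$ be the tautological Lie algebra, and put
$$\Xi=\lim_rK\otimes\mathrm{Prim}_r\mathrm{CE}(\mathbf X)\in\mathcal R.$$

**Lemma 7.1.** *If $W$ is a finite wedge of circles, then $\mathrm{map}_{\mathcal R}(\mathrm{cot}(\mathbf X^W),\Xi)=0$.*

*Proof.* We first show that, for every finite pointed set $S$, the natural map
$$K\otimes\Sigma^\infty\mathrm{Map}_*(S,W)\to\mathrm{map}_{\mathcal R}\big(\mathrm{cot}(\mathbf X^W),K\otimes\mathrm{cot}(\mathbf X^S)\big)$$
is an equivalence. Splitting both sides into cross effects reduces this to
$$K\otimes W^{\wedge i}\to\mathrm{map}_{\mathcal R}\big(\mathrm{cot}(\mathbf X^W),K\otimes(\mathrm{cot}\,\mathbf X)^{\otimes i}\big).$$

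By the adjunctions $\mathrm{cot}\dashv\mathrm{triv}$ and $\mathrm{diagonal}\dashv\oplus$, the target is the spectrum of natural transformations
$$\mathrm{Sym}^{>0}(V_1^W\oplus\dots\oplus V_i^W)\to K\otimes V_1\otimes\dots\otimes V_i .$$
A summand that is constant in some variable, or homogeneous of degree at least two in it, has no maps to a functor exact in that variable. Only $V_1^W\otimes\dots\otimes V_i^W$ contributes. It gives $K\otimes W^{\wedge i}$, through evaluation at points of $W$, as required.

Taking weighted limits, we get
$$\mathrm{map}_{\mathcal R}(\mathrm{cot}(\mathbf X^W),\Xi)=\lim_rK\otimes\mathrm{Prim}_rC,\qquad C=L_{K(n)}\Sigma^\infty_+W.$$

We now compute in $\mathcal P$. Only the Künneth isomorphism is used, so $p=2$ is allowed. Let $\pi=\pi_1W$. The augmentation ideal of $\mathbb S[\pi]$ is a free module. So (1) gives
$$K_*\Omega C=\lim_ck[\pi]/\mathfrak m^c=\lim_Pk[P],$$
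where $P$ runs through the finite $p$-group quotients of $\pi$.

Each coalgebra $k[P]$ is cosemisimple. The cobar spectral sequence therefore gives $K_*\Omega^2C=k$. By Lemma 2.2, $\Omega^2\mathrm{Prim}\,C=\mathrm{Prim}\,\Omega^2C$ has zero homology in $\mathcal V$. That is, $K_*\mathrm{Prim}_rC$ is pro-zero, and the limit above vanishes. ∎

For $X\in\mathcal L$, each $\mathrm{Prim}_r\mathrm{CE}(X)$ is dualizable. Let $\lambda\colon\mathcal R\to\mathcal K$ be the colimit-preserving functor given by the coend with
$$X\mapsto\operatorname{colim}_r(\mathrm{Prim}_r\mathrm{CE}(X))^\vee.$$
Then $\mathrm{map}(\lambda G,K)=\mathrm{map}_{\mathcal R}(G,\Xi)$.

The object $\mathrm{Prim}_r\mathrm{CE}(\Omega\mathbf X)$ is finitely built from the objects in Lemma 7.1. On the other hand, the unit gives a nonzero map $\mathbf X\to\Xi$: its composite to $K\otimes\mathrm{cot}\,\mathbf X$ is nonzero on any nonzero compact free algebra. Hence
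$$\lambda\big(\mathrm{Prim}_r\mathrm{CE}(\Omega\mathbf X)\big)=0\ \text{ for all }r,\qquad\lambda(\mathbf X)\ne0.\tag{6}$$

It remains to realize $\lambda$ by a change of category. The category
$$\mathcal N=\mathrm{Fun}^L(\mathcal R,\mathcal K)\simeq\mathrm{Fun}(\mathcal L^{op},\mathcal K)$$
is a presentable $\mathcal R$-module. Evaluation at the unit of $\mathcal R$ corresponds to evaluation at $0\in\mathcal L$, so it preserves limits. It sends $G\otimes\lambda$ to $\lambda(G)$.

Let $\mathcal C'$ be the free presentably symmetric monoidal $\mathcal R$-algebra on $\mathcal N$. It is the product of the symmetric powers of $\mathcal N$. Let $\mathcal C$ be the category of modules over the free commutative algebra $\mathrm{Sym}(\lambda)$ in $\mathcal C'$. Then $\mathcal C$ is $K(n)$-local, and there are functors
$$f\colon\mathcal R\to\mathcal C,\qquad g\colon\mathcal C\to\mathcal C'\to\mathcal N\to\mathcal K .$$
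Here $f$ is a symmetric monoidal left adjoint, $g$ preserves limits, and $gf=\lambda$.

Put $Y=\Omega f(\mathbf X)$. The functor $f$ commutes with $\Omega$, $\mathrm{CE}$ and $\mathrm{Prim}_r$. By Lemma 2.2 and (6),
$$g(\mathrm{Prim}\,\mathrm{CE}(Y))=0,\qquad g(Y)\ne0.$$
So $\eta_Y$ is not an equivalence, and $U_1$ is not fully faithful. ∎
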